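\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sour}{\mathsf{s}}
\newcommand{\tar}{\mathsf{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\fl}{\mathrm{flat}}
\newcommand{\out}{\mathrm{out}}
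\newcommand{\inn}{\mathrm{in}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\toto}{\rightrightarrows}

\title{\bfseries Van Est theorem for oscillatory cochains and the quantization of symplectic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multiplication of a symplectic groupoid is expected to be the classical limit of an associative product given by a Fourier integral operator. We construct such products, associative to all orders in $\hbar$, and we classify them. Our main result states that expansion at the units is an equivalence between these products and formal star products. It holds on a fixed neighborhood of the units for every Poisson manifold, integrable or not. It holds on the whole groupoid when the latter is Hausdorff and has $2$-connected source fibers, and no polarization is required. The proof rests on Van Est theorems for homogeneous cochains and for cochains which are flat along the units. As applications, we obtain non-formal star products on all Poisson manifolds, a quantization of the source and target maps, and a Van Est theorem for Hochschild cohomology.
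\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a Lie group with Lie algebra $\g$. Differentiating a smooth cochain once in each argument at the unit, and antisymmetrizing, gives a chain map
$$
\mathrm{VE}: C^n(G)\longrightarrow \Lambda^n\g^*.
$$
When $G$ is $n_0$-connected, Van Est \cite{vE} showed that it is bijective in cohomology for $n\le n_0$ and injective for $n=n_0+1$. The map was extended to Lie groupoids by A.~Weinstein and P.~Xu \cite{WX}, and the theorem in all degrees is due to M.~Crainic \cite{Cr} (see also \cite{LBM}, and \cite{CdH} for simplicial manifolds). A.~Cabrera and T.~Drummond \cite{CD} refined it to the cochains on a VB-groupoid which are homogeneous along the fibers.

The motivation of \cite{WX} was quantization. If a Poisson manifold $M$ is integrated by a symplectic groupoid $\G$, the graph of the multiplication is a Lagrangian submanifold of $\G\times\overline\G\times\overline\G$. M.~Karasev, A.~Weinstein and S.~Zakrzewski \cite{Ka,We,Za} proposed to quantize this submanifold to an associative product. In semiclassical terms, the product should be a Fourier integral operator. In coordinates, it should multiply plane waves by the rule
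\begin{equation}\label{eq:plane}
e^{ip_1\cdot x/\hbar}\star e^{ip_2\cdot x/\hbar}=a(p_1,p_2,x,\hbar)\,e^{iS(p_1,p_2,x)/\hbar},\qquad a\sim\sum_{k\ge0}\hbar^ka_k,
\end{equation}
where $S$ is a generating function for the multiplication of $\G$. A formal star product, whose existence is Kontsevich's theorem \cite{Ko}, retains at most the Taylor series of $S$ and of the $a_k$ at $p=0$. It cannot multiply functions which oscillate with frequency $1/\hbar$, and it does not see the groupoid away from its units. The problem is to find the functions $a_k$ themselves, on a domain which does not depend on $k$.

Karasev and Maslov \cite{KM} developed this construction in the leading orders in $\hbar$, and they introduced the sheaves of wave packets that we use below. The Taylor series of $S$ was extracted from formal star products by Cattaneo, Dherin and Felder \cite{CDF} and by Karabegov \cite{Kb}. A calculus for operators of the type \eqref{eq:plane} was set up in \cite{CDW}, and their relation to integrability has been investigated by Cabrera and R.~L.~Fernandes. The closest results to ours are those of Cabrera \cite{Ca}, who constructed the phase $S$ as an actual function, and of Cabrera and Ledesma \cite{CL}, who constructed and classified the leading amplitudes $a_0$. Complete solutions are known in special cases, such as duals of Lie algebroids \cite{LR,Ri}, and there is a general scheme for groupoids with a multiplicative polarization \cite{Ha}. To our knowledge, neither existence nor uniqueness to all orders was known for a general Poisson manifold.

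In this paper, we prove both. We consider two kinds of domains:
\begin{itemize}
\item a fixed neighborhood of the units in the local symplectic groupoid of an \emph{arbitrary} Poisson manifold $M$;
\item an entire Hausdorff symplectic groupoid $\G\toto M$ with $2$-connected source fibers.
\end{itemize}
A \emph{quantization} of the domain is an elliptic Fourier integral operator, associated with the multiplication, which is associative modulo $O(\hbar^\infty)$. Our main result, Theorem \ref{thm:main}, says that every formal star product on $M$ is equivalent to the expansion of a quantization, and that every equivalence between two such expansions lifts to a unique equivalence between the quantizations. Hence quantizations exist, and they are classified by formal deformations of the Poisson structure.

The idea is already visible for $M=\g^*$. Here $S(p_1,p_2,x)=\langle x,p_1p_2\rangle$, where $p_1p_2$ is the Baker--Campbell--Hausdorff product. If the amplitude does not depend on $x$, associativity of \eqref{eq:plane} reads
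$$
a(p_1,p_2)\,a(p_1p_2,p_3)=a(p_2,p_3)\,a(p_1,p_2p_3),
$$
that is, $\log a$ is a $2$-cocycle on the local group. Suppose that we know a solution only as a power series in $p$. We could try to prove that the series converges, but this approach has no future for Poisson structures which are merely smooth. Instead, we choose any smooth function $a$ with the given Taylor series. Then $\delta\log a$ is a $3$-cocycle which vanishes to infinite order at the unit. The Van Est map only involves finitely many derivatives at the unit, so it kills this cocycle. One can therefore correct $a$ to an exact solution, and one can do so without changing its Taylor series.

For a general Poisson manifold, associativity is an infinite system of nonlinear equations for the $a_k$. We show that the relevant multilinear Fourier integral operators, which we call \emph{oscillatory cochains}, form a deformation of the differentiable cochain complex of the groupoid. The system then splits in two. Its Taylor series at the units is governed by homogeneous cochains on the VB-groupoid $T^*M\toto M$. The remainder is governed by cochains which are flat along the units, and we prove that these have no cohomology in degrees up to $3$.

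We give three applications. Every Poisson manifold carries a non-formal star product, defined by oscillatory integrals, and a groupoid of the second kind above yields an associative algebra of wave packets (Corollaries \ref{cor:local} and \ref{cor:global}). The source and target maps quantize to commuting representations of the star product (Corollary \ref{cor:dual}). Finally, oscillatory cochains satisfy a Van Est theorem with values in Hochschild cohomology (Theorem \ref{thm:HH}). Throughout, associativity is modulo $O(\hbar^\infty)$; we make no claim about a fixed value of $\hbar$. Kontsevich's theorem is used as an input, and is not reproved.

\paragraph{Outline of the paper.}
\begin{itemize}
\item Section \ref{sec:flat} introduces the domains on which we work and proves the two cohomological statements, for flat and for homogeneous cochains.
\item Section \ref{sec:osc} defines oscillatory cochains, describes their expansion at the units and proves the main theorem.
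\item Section \ref{sec:app} contains the applications.
\end{itemize}
The gluing of wave packets on a global groupoid is a separate technical point, and it is carried out in the Appendix.

\section{Flat and homogeneous cochains}\label{sec:flat}

This section provides the cohomological input for the rest of the paper. Manifolds are Hausdorff and second countable. Cochains are complex valued and are not assumed to be normalized.

\subsection{Admissible domains}

Let $\G\toto M$ be a Lie groupoid with source $\sour$, target $\tar$ and Lie algebroid $\g$. Its nerve $B_n\G$ consists of the tuples $(g_1,\dots,g_n)$ with $\sour(g_i)=\tar(g_{i+1})$. We write $\partial_i$ for the faces and $s_i$ for the degeneracies. Thus $\partial_0$ deletes $g_1$ (for $n=1$ it is $\sour$), and $s_0$ inserts a unit in front of $g_1$. We regard $M$ as the submanifold of $B_n\G$ formed by the tuples of units.

Suppose that $(\G,\omega)$ is a symplectic groupoid. Then $M$ is Lagrangian, and we identify a neighborhood of $M$ with a neighborhood of the zero section of $T^*M$, with $\omega=d(\xi\,dx)$. Our signs are such that $\{x^j,\xi_k\}=\delta^j_k$ and $\tar$ is a Poisson map.

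Every Poisson manifold $M$ has a local symplectic groupoid, which we may take to be open in $T^*M$ \cite{CoDW,Ka}. Choose an open neighborhood $V$ of $M$ in it which is so small that composable pairs in $V$ can be multiplied, composable triples in $V$ are associative, and right translations by elements of $V$ are local diffeomorphisms between source fibers. We take $V$ to be the image of a fiberwise star-shaped open subset of $\g$ under a tubular neighborhood map compatible with $\sour$. This gives a scaling $g\mapsto\lambda g$ of $V$, for $\lambda\in[0,1]$, with $\sour(\lambda g)=\sour(g)$. The composable $n$-tuples for which all the products $g_i\cdots g_j$ lie in $V$ form a simplicial manifold $B_\bullet V$.

We shall solve infinitely many equations in succession, so we cannot afford to shrink the domain at each step. The next lemma avoids this.

\begin{lemma}\label{lem:domain}
There is an open simplicial subset $U_\bullet\subset B_\bullet V$, with $U_0=M$ and $U_1=V$, such that all the maps $\partial_0:U_{n+1}\to U_n$ have contractible fibers.
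\end{lemma}

\begin{proof}
For a composable tuple $g=(g_1,\dots,g_n)$, put $\lambda g=(\lambda g_1,g_2,\dots,g_n)$. For $n\ge2$, let $U_n$ be the set of those $g$ such that, for all $\lambda\in[0,1]$, the tuple $\lambda g$ lies in $B_nV$ and has all its faces in $U_{n-1}$. This set is open because $[0,1]$ is compact. It is stable under scaling, and its faces lie in $U_{n-1}$.

We prove by induction that $s_jU_{n-1}\subset U_n$. If $g\in U_{n-1}$, then $\lambda(s_jg)$ equals $s_0g$ for $j=0$ and $s_j(\lambda g)$ for $j>0$. In both cases it is a degeneracy of some $h\in U_{n-1}$. Its faces are either $h$ or degeneracies of faces of $h$, so they lie in $U_{n-1}$. Finally, the scaling contracts the fiber of $\partial_0$ over a point $h$ to $s_0h$.
\end{proof}

\begin{definition}
An \emph{admissible domain} for a Poisson manifold $M$ is a simplicial manifold $U_\bullet$ of one of the following two types.
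\begin{itemize}
\item \emph{Local:} $U_\bullet$ is as in Lemma \ref{lem:domain}. We then set $n_0=\infty$.
\item \emph{Global:} $U_\bullet=B_\bullet\G$, where $\G$ is a Hausdorff symplectic groupoid of $M$ whose source fibers are $n_0$-connected for some $n_0\ge2$.
\end{itemize}
\end{definition}

In both cases, $\partial_0:U_{n+1}\to U_n$ is a submersion with $n_0$-connected fibers and with section $s_0$.

\begin{example}
Suppose that $M$ has a Hausdorff symplectic groupoid with simply connected source fibers. Each source fiber is a principal bundle over a symplectic leaf, and Lie groups have trivial $\pi_2$. Hence the groupoid is admissible as soon as all the leaves have trivial $\pi_2$. It is also admissible whenever its source fibers are Lie groups, as for duals of Lie algebras and for complete Poisson--Lie groups.
\end{example}

\begin{lemma}\label{lem:top}
For an admissible domain, $H^k(U_n,M;\Gamma)=0$ for all $k\le2$ and all abelian groups $\Gamma$. In particular:
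\begin{enumerate}
\item a closed $1$-form on $U_n$ whose pull-back to $M$ is zero has a unique primitive vanishing on $M$;
\item a nowhere zero function on $U_n$ which equals $1$ on $M$ has a unique logarithm vanishing on $M$;
\item a section of a complex line bundle over $U_n$ which has no zeros on $M$ agrees near $M$ with a nowhere zero section.
\end{enumerate}
\end{lemma}

\begin{proof}
A submersion is a Serre microfibration, and a microfibration with $2$-connected fibers is a $3$-connected map \cite[Prop.~2.6]{GRW}. Thus $\partial_0^n:U_n\to M$ is bijective on $\pi_k$ for $k\le2$, and so is its section $M\to U_n$. Hence the pair $(U_n,M)$ is $2$-connected. The obstructions in the three statements lie in $H^1(U_n,M;\C)$, $H^1(U_n,M;\Z)$ and $H^2(U_n,M;\Z)$, respectively, and uniqueness follows from the vanishing of $H^0$.
\end{proof}

\subsection{Van Est theorem for flat cochains}

Let $C^n(U)=C^\infty(U_n)$, with differential $\delta=\sum_i(-1)^i\partial_i^*$. A function on $U_n$, or a section of a vector bundle, is called \emph{flat} if it vanishes to infinite order along $M$. All the simplicial maps preserve $M$, so the flat cochains form a subcomplex $C^\bullet_\fl(U)$. Note that $C^0_\fl(U)=0$.

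\begin{theorem}\label{thm:flat}
For an admissible domain, $H^n(C^\bullet_\fl(U))=0$ for all $n\le n_0+1$. In particular, this holds for $n\le3$.
\end{theorem}

\begin{proof}
We use the double complex of \cite{Cr,LBM} and keep track of flatness. Let $\mathcal C^{n,q}$ be the space of flat $q$-forms along the fibers of $\partial_0:U_{n+1}\to U_n$. The vertical differential $d$ is the fiberwise de Rham differential, and the horizontal one is $\delta'=\sum_{i=0}^{n+1}(-1)^i\partial_{i+1}^*$. They commute because $\partial_0\partial_{i+1}=\partial_i\partial_0$.

\emph{Rows.} Right translation identifies the tangent space to the fiber at $(g_0,\dots,g_n)$ with $\g_{\tar(g_0)}$, and in these terms each $\partial_{i+1}$ acts as the identity. The map $s_0$ also preserves $\tar(g_0)$, so it defines an operator $s_0^*:\mathcal C^{n+1,q}\to\mathcal C^{n,q}$. The simplicial identities give $s_0^*\delta'+\delta's_0^*=\id$ for $n>0$. For $n=0$ they give $s_0^*\delta'\alpha=\alpha-\tar^*(\alpha|_M)$, which equals $\alpha$ by flatness. So the rows are exact in every degree, including degree $0$.

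\emph{Columns.} The fibers are connected and $s_0$ is a section, so the kernel of $d$ on $\mathcal C^{n,0}$ is $\partial_0^*C^n_\fl(U)$. Let $\alpha\in\mathcal C^{n,q}$ be closed, with $1\le q\le n_0$. The fiberwise de Rham cohomology of a submersion with $n_0$-connected fibers vanishes in these degrees \cite{Cr}, so $\alpha=d\beta$ for some $\beta$ which need not be flat.

Choose a tubular neighborhood of $s_0(U_n)$ compatible with $\partial_0$. On it, the radial homotopy gives another primitive $\beta'$ of $\alpha$, and $\beta'$ is flat because the radial contraction fixes $M$. If $q=1$, then $\beta-\beta'$ is the pull-back of a function on $U_n$, which we subtract from $\beta$. If $q>1$, then $\beta-\beta'=d\gamma$ on the tubular neighborhood. We then subtract $d(\chi\gamma)$ from $\beta$, where $\chi$ is a cut-off function equal to $1$ near $s_0(U_n)$. In both cases the new primitive equals $\beta'$ near $M$, so it is flat.

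The columns, augmented by $C^\bullet_\fl(U)$, are therefore exact up to degree $n_0$. It follows that $H^n(C^\bullet_\fl(U))$ injects into the cohomology of the total complex for $n\le n_0+1$. The latter is zero, since the rows are exact.
\end{proof}

\subsection{Homogeneous cochains and polydifferential operators}

Let $D^n$ be the space of $n$-differential operators on $C^\infty(M)$, of locally finite order, with $D^0=C^\infty(M)$. Let $b:D^n\to D^{n+1}$ be the Hochschild differential of the pointwise product. By the \emph{order} of an operator we mean the total number of derivatives in all its arguments.

The principal symbol of an operator of order at most $j$ is a $j$-homogeneous function on $(T^*M)^{\oplus n}$. This space is the nerve of $T^*M\toto M$, seen as a VB-groupoid under fiberwise addition, and the symbol takes $b$ to $\delta$. The Van Est theorem for homogeneous cochains \cite{CD} then gives
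\begin{equation}\label{eq:hom}
H^n_{j\text{-hom}}(T^*M)=
\begin{cases}
\Gamma(\Lambda^nTM\otimes\C)&\text{if } j=n,\\
0&\text{if } j\ne n.
\end{cases}
\end{equation}
For $j=n=2$, the class of a cocycle is its antisymmetrization. Formula \eqref{eq:hom} is the graded form of the Hochschild--Kostant--Rosenberg theorem, and we use it as follows.

\begin{lemma}\label{lem:order}
Let $E\in D^n$ be such that $bE$ has order at most $w$. Assume either that $w\ge n$, or that $n=2$, $w=1$ and $E(f,g)-E(g,f)$ has order at most $1$. Then $E=bF+E'$, where $F\in D^{n-1}$ and $E'$ has order at most $w$. If $n\le1$, then $E$ itself has order at most $w$.
\end{lemma}

\begin{proof}
Since $b$ commutes with multiplication of the output by a function, a partition of unity reduces us to the case where $E$ has finite order $j$. If $j>w$, the symbol of $E$ is a $j$-homogeneous cocycle. By \eqref{eq:hom} it is a coboundary, unless $j=n$. That can only happen for $j=n=2$ and $w=1$, and then the symbol is symmetric, so it is again a coboundary. Subtracting some $bF$ thus lowers the order. It also preserves the hypotheses, because $bF$ is symmetric when $n=2$. We conclude by induction on $j$. The last statement holds because $b$ vanishes on $D^0$.
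\end{proof}

\section{Oscillatory cochains and the quantization theorem}\label{sec:osc}

We now attach to an admissible domain a deformation of its cochains, made of Fourier integral operators. After comparing it with polydifferential operators, we prove our main theorem.

\subsection{Wave packets and Fourier integral operators}

We first recall the facts from semiclassical analysis that we need; see \cite[Ch.~8]{GS}, \cite{Du}, \cite[Ch.~8]{Zw} and, for the symbol calculus, \cite[Ch.~25]{Ho}. We fix positive densities in order to identify half-densities with functions.

A \emph{wave packet} on a manifold $X$ is a family $u=(u_\hbar)_{0<\hbar\le1}$ of smooth functions with the following properties. The supports lie in a fixed compact set, the $L^2$ norms grow at most polynomially in $1/\hbar$, and $u=Bu+O(\hbar^\infty)$ in $C^\infty$ for some semiclassical pseudodifferential operator $B$ with compactly supported symbol. We identify wave packets which differ by $O(\hbar^\infty)$ in $C^\infty$. The wave front set $\WF(u)\subset T^*X$ is compact, and it is empty only for $u=0$. Wave packets are the compactly supported sections of a sheaf $\cW_X$ on $T^*X$, and $\WF(u)$ is the support of $u$. The stalk at $z$ is the quotient by the wave packets with $z\notin\WF(u)$.

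Let $\Lambda\subset T^*X\times\overline{T^*Y}$ be a Lagrangian submanifold, and let $\varphi$ be a function on it with $d\varphi=(\xi\,dx-\eta\,dy)|_\Lambda$. We consider the kernels
\begin{equation}\label{eq:FIO}
(2\pi\hbar)^{-(N+\dim Y)/2}\int_{\R^N}e^{i\Phi(x,y,\vartheta)/\hbar}\,a(x,y,\vartheta,\hbar)\,d\vartheta .
\end{equation}
Here $\Phi$ is a nondegenerate phase function which parametrizes an open subset of $\Lambda$ and equals $\varphi$ on its critical set. The amplitude is compactly supported and has an expansion $a\sim\sum_{k\ge0}\hbar^ka_k$. The microlocal germs of these kernels form a sheaf $\cI(\Lambda,\varphi)$ on $\Lambda$, with the following properties.

\begin{itemize}
\item[(F1)] As a sheaf of $\C[[\hbar]]$-modules, $\cI(\Lambda,\varphi)$ is locally isomorphic to $C^\infty_\Lambda[[\hbar]]$. Where $\Phi$ can be taken of the form $S(p,x)-p\cdot y$, every germ has a unique amplitude $\sum\hbar^ka_k(p,x)$ independent of $y$, and this gives such an isomorphism. The reduction modulo $\hbar$ is the \emph{symbol} $\sigma$. It takes values in a line bundle over $\Lambda$, the product of the half-density and Maslov bundles. A section is \emph{elliptic} if its symbol has no zeros.

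\item[(F2)] Kernels act on wave packets and can be composed, in all or in some of the variables. The wave front set of the result is contained in the composite of the wave front sets. If two relations compose transversally, and the intermediate point is unique, composition is defined on germs and lands in the sheaf $\cI$ of the composite relation. The functions $\varphi$ add up, and the symbols multiply by means of an isomorphism of line bundles.

\item[(F3)] If $\Lambda$ is the graph of a symplectomorphism, elliptic sections are invertible and induce isomorphisms between the sheaves $\cW$. Conjugation by them acts on the symbols of pseudodifferential operators through the symplectomorphism. The Liouville half-density and the Maslov bundle reduce the structure group of the symbol bundle to the group $\mu_8$ of eighth roots of unity. These reductions are compatible with composition and contain the symbol of the identity.
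\end{itemize}

\subsection{Oscillatory cochains}

Let $U_\bullet$ be an admissible domain. An \emph{atlas} for it consists of:
\begin{itemize}
\item a $1$-form $\theta$ on $U_1$ with $d\theta=\omega$;
\item a locally finite open cover $\{V_\alpha\}$ of $U_1$, with open embeddings $\kappa_\alpha:V_\alpha\to T^*X_\alpha$ and real functions $f_\alpha$ such that $\kappa_\alpha^*(\xi\,dx)=\theta+df_\alpha$;
\item elliptic sections $T_{\alpha\beta}$ of $\cI(\mathrm{graph}\,\kappa_\alpha\kappa_\beta^{-1},\,f_\alpha-f_\beta)$ over $V_\alpha\cap V_\beta$, such that $T_{\alpha\beta}T_{\beta\gamma}=T_{\alpha\gamma}$.
\end{itemize}
On some neighborhood of $M$, we require that every chart be the given identification with $T^*M$, that $f_\alpha=0$ and that $T_{\alpha\beta}=\id$. A local domain has an atlas with the single chart $U_1\subset T^*M$. A global domain has an atlas by Proposition \ref{prop:atlas}. We fix an atlas from now on. The $T_{\alpha\beta}$ glue the sheaves $\cW_{X_\alpha}$ to a sheaf of wave packets $\cW$ on $U_1$.

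The graph of the $n$-fold multiplication,
$$
\Lambda_n=\{(g_1\cdots g_n;\,g_1,\dots,g_n)\}\subset U_1\times\overline{U_1}{}^{\,n},
$$
is a Lagrangian submanifold, which we identify with $U_n$. For $n=0$ it is $M\subset U_1$. The $1$-form $\theta(g_1\cdots g_n)-\sum_j\theta(g_j)$ on $U_n$ is closed and pulls back to zero on $M$. Let $\varphi_n$ be its primitive vanishing on $M$, given by Lemma \ref{lem:top}.

In charts $\alpha_0$ for the output and $\alpha_1,\dots,\alpha_n$ for the inputs, consider the sheaf $\cI(\Lambda_n,\,\varphi_n+f_{\alpha_0}-\sum_{j\ge1}f_{\alpha_j})$. Composition with the $T_{\alpha\beta}$ glues these sheaves to a sheaf on $U_n$, and glues their symbol bundles to a line bundle $L_n\to U_n$.

\begin{definition}
An \emph{oscillatory $n$-cochain} is a global section of this sheaf. The space of all of them is denoted by $\cO(n)$.
\end{definition}

By (F1), $\cO(n)$ is complete for the $\hbar$-adic topology and has no $\hbar$-torsion. The symbol $\sigma:\cO(n)\to\Gamma(L_n)$ has kernel $\hbar\,\cO(n)$. By a partition of unity, every section of $L_n$ is the symbol of a cochain with the same support. We have $\cO(0)=C^\infty(M)[[\hbar]]$, while $\cO(1)$ is the algebra of pseudodifferential operators on $U_1$. We trivialize $L_1$ by $\sigma(\id)$.

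For $1\le i\le n$ and $k\ge0$, define maps from $U_{n+k-1}$ to $U_k$ and to $U_n$ by
$$
\inn(g)=(g_i,\dots,g_{i+k-1}),\qquad \out(g)=(g_1,\dots,g_{i-1},\,g_i\cdots g_{i+k-1},\,g_{i+k},\dots).
$$
For $k=0$, the first map is the object in position $i$ and the second inserts its unit. Both are simplicial operators, so they do preserve $U_\bullet$.

\begin{lemma}\label{lem:operad}
Composition in the $i$-th input defines $\C[[\hbar]]$-bilinear maps
$$
\circ_i:\cO(n)\times\cO(k)\to\cO(n+k-1),
$$
which obey the same rules as insertions of multilinear maps. There are isomorphisms $\out^*L_n\otimes\inn^*L_k\cong L_{n+k-1}$ under which
\begin{equation}\label{eq:symb}
\sigma(A\circ_iB)=\out^*\sigma(A)\otimes\inn^*\sigma(B).
\end{equation}
\end{lemma}

\begin{proof}
The projection $U_n\to U_1$ to the $i$-th arrow is a submersion, so $\Lambda_n$ and $\Lambda_k$ compose transversally. Near a point $g\in U_{n+k-1}$ the composite is $\Lambda_{n+k-1}$, and the intermediate point $g_i\cdots g_{i+k-1}$ is unique. Moreover, $\out^*\varphi_n+\inn^*\varphi_k=\varphi_{n+k-1}$, since both sides have the same differential and vanish on $M$. By (F2), the germs of $A$ at $\out(g)$ and of $B$ at $\inn(g)$ determine a germ at $g$, whose symbol is \eqref{eq:symb}. It does not depend on the charts, by the cocycle condition. The rules for iterated compositions follow from Fubini's theorem.
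\end{proof}

The classical counterpart of this structure is the operad of Lagrangian submanifolds of \cite{CDF2}.

\subsection{Expansion at the units}

Inserting elements of $\cO(0)$ in all the inputs of $A\in\cO(n)$ gives a multilinear map
$$
\tau(A):(f_1,\dots,f_n)\longmapsto A(f_1,\dots,f_n)\in C^\infty(M)[[\hbar]].
$$
By Lemma \ref{lem:operad}, $\tau$ commutes with compositions. It only depends on the germ of $A$ along $M$. We denote its image by $\cD(n)$ and its kernel by $\cK(n)$.

Let us compute $\tau$ in coordinates on $M$. Write $(y_j,p_j)$ for the inputs and $(x,\xi)$ for the output in $\Lambda_n$, and put $p=(p_1,\dots,p_n)$. Along $M$, a tangent vector to $\Lambda_n$ with $\dot p=0$ is tangent to $M$. Hence $(p,x)$ are coordinates on $\Lambda_n$ near $M$, and $M=\{p=0\}$. The function $S=\varphi_n+\sum_jp_j\cdot y_j$ satisfies $dS=\xi\,dx+\sum_jy_j\,dp_j$. Since $S=0$ and $y_j=x$ on $M$,
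$$
S(p,x)=x\cdot(p_1+\dots+p_n)+R(p,x),\qquad R=O(|p|^2).
$$
By (F1), near $M$ the cochain $A$ is the operator
\begin{equation}\label{eq:local}
(2\pi\hbar)^{-n\dim M}\int e^{i(S(p,x)-\sum p_j\cdot y_j)/\hbar}\,a(p,x,\hbar)\,f_1(y_1)\cdots f_n(y_n)\,dy\,dp .
\end{equation}
Integrate in $y$, substitute $p=\hbar\zeta$ and expand in $\hbar$. We find that $\tau(A)\in D^n[[\hbar]]$, and that its full symbol, with $\zeta_j$ standing for $-i\partial$ acting on $f_j$, is
\begin{equation}\label{eq:tau}
e^{iR(\hbar\zeta,x)/\hbar}\;\hat a(\hbar\zeta,x,\hbar).
\end{equation}
Here $\hat a$ is the Taylor series of $a$ in $(p,\hbar)$. The first factor is a power series in $\hbar$ with constant term $1$. By Borel's lemma, $\hat a$ can be any power series in $(p,\hbar)$ with smooth coefficients.

\begin{lemma}\label{lem:tau}
The map $\tau$ has the following properties.
\begin{enumerate}
\item An operator $E\in D^n$ has order at most $w$ if and only if $\tau(A)=\hbar^wE+O(\hbar^{w+1})$ for some $A\in\cO(n)$.
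\item The image $\cD(n)$ is $\hbar$-adically closed in $D^n[[\hbar]]$.
\item If $\hbar A\in\cK(n)$, then $A\in\cK(n)$. The symbols of the elements of $\cK(n)$ are exactly the flat sections of $L_n$.
\item If $m\in\cO(2)$ and $\tau(m)(f,g)=fg+\hbar C_1(f,g)+O(\hbar^2)$, then $C_1(f,g)-C_1(g,f)-i\{f,g\}$ has order at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A monomial $\hbar^kp^\alpha$ of $\hat a$ becomes $\hbar^{k+|\alpha|}\zeta^\alpha$ under the substitution $p=\hbar\zeta$. So the series of the form $\hat a(\hbar\zeta,x,\hbar)$ are exactly those whose coefficient of $\hbar^w$ has degree at most $w$ in $\zeta$, for every $w$. Such a series determines $\hat a$.

This gives (1) and (2) in a chart. To globalize, multiply the output by a partition of unity on $M$. Each piece is realized by an amplitude supported near $p=0$ over a compact subset of a chart, and the sum of the pieces is locally finite.

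It also shows that $A\in\cK(n)$ if and only if all the $a_k$ are flat, in every chart. This proves (3): to lift a flat section, cut it into pieces and use amplitudes independent of $\hbar$ for the pieces which meet $M$.

For (4), note that if $p_1=0$, then the first arrow is a unit. Hence $y_2=x$, and $y_1$ is the target of $(x,p_2)$. Similarly, $y_1=x$ if $p_2=0$. Since $y_j=\partial S/\partial p_j$, it follows that
$$
R=B^{jk}(x)\,p_{1j}p_{2k}+O(|p|^3),\qquad \tar^j(x,\xi)=x^j+B^{jk}(x)\,\xi_k+O(|\xi|^2).
$$
As $\tar$ is Poisson, the bracket of the coordinates $x^j,x^k$ on $M$ is $B^{kj}-B^{jk}$. By \eqref{eq:tau}, $C_1(f,g)$ equals $-iB^{jk}\partial_jf\,\partial_kg$ up to an operator of order at most $1$.
\end{proof}

\subsection{The quantization theorem}

A \emph{star product} on $M$ is an associative product $\star\in D^2[[\hbar]]$ on $C^\infty(M)[[\hbar]]$ such that
$$
f\star g=fg+O(\hbar),\qquad f\star g-g\star f=i\hbar\{f,g\}+O(\hbar^2).
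$$
We do not insist that its unit be the constant $1$, which can always be arranged by an equivalence. An \emph{equivalence} from $\star$ to $\star'$ is a series $T\in\id+\hbar D^1[[\hbar]]$ with $T(f\star g)=Tf\star'Tg$. Kontsevich \cite{Ko} proved that equivalence classes of star products correspond bijectively to formal deformations of the Poisson structure, up to formal diffeomorphisms. In particular, star products exist.

For $m\in\cO(2)$ and $A\in\cO(n)$, put
$$
\as(m)=m\circ_1m-m\circ_2m,\qquad
b_mA=m\circ_2A+\sum_{i=1}^n(-1)^iA\circ_im+(-1)^{n+1}m\circ_1A .
$$
Expanding the definitions gives the usual identities
\begin{equation}\label{eq:bianchi}
b_m\,\as(m)=0,\qquad \as(m+B)=\as(m)-b_mB+\as(B).
\end{equation}
We use the same notation for polydifferential operators.

\begin{definition}
A \emph{quantization} of $U_\bullet$ is an elliptic cochain $m\in\cO(2)$ such that $\as(m)=0$ and $\tau(m)(f,g)=fg+O(\hbar)$. An elliptic $P\in\cO(1)$ acts on quantizations by $P\cdot m=P\circ m\circ(P^{-1},P^{-1})$, whenever $\tau(P)=\id+O(\hbar)$. We call such a $P$ an \emph{equivalence} from $m$ to $P\cdot m$.
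\end{definition}

The next lemma links these notions to groupoid cohomology.

\begin{lemma}\label{lem:delta}
Let $m\in\cO(2)$ be elliptic, with $\as(m)\in\hbar\,\cO(3)$. Then $m$ determines trivializations of the bundles $L_n$, $n\ge1$, in which $\sigma(b_mA)=\delta\,\sigma(A)$.
\end{lemma}

\begin{proof}
All the ways of multiplying $n$ arguments with $m$ agree modulo $\hbar$, so they have the same nowhere zero symbol. We use it to trivialize $L_n$. Then \eqref{eq:symb} becomes a product of functions, and $\sigma(m)=1$. The terms of $b_mA$ have symbols $\partial_0^*\sigma(A),\dots,\partial_{n+1}^*\sigma(A)$, in this order and with alternating signs.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $M$ be a Poisson manifold, and let $U_\bullet$ be an admissible domain for it, local or global.
\begin{enumerate}
\item For every quantization $m$ of $U_\bullet$, the expansion $\tau(m)$ is a star product. Every star product on $M$ is equivalent to one of this form.
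\item For any two quantizations $m$ and $m'$, the map $P\mapsto\tau(P)$ is a bijection from the equivalences $m\to m'$ to the equivalences $\tau(m)\to\tau(m')$.
\end{enumerate}
Consequently $U_\bullet$ admits quantizations, and their equivalence classes correspond bijectively to formal deformations of the Poisson structure, up to formal diffeomorphisms.
\end{theorem}

\begin{proof}
If $m$ is a quantization, then $\tau(m)$ is associative. The coefficient of $\hbar$ in its commutator is therefore a bivector field. By Lemma \ref{lem:tau}(4) it equals $i\{\cdot,\cdot\}$, because a bivector field of order at most $1$ is zero. So $\tau(m)$ is a star product. We prove the rest of (1) in Steps 1 to 3, and (2) in Steps 4 to 6.

\medskip\noindent\emph{Step 1: every star product $\star$ is equivalent to an element of $\cD(2)$.}
By Lemma \ref{lem:tau}(1), there is an $m\in\cO(2)$ with $\tau(m)=\star+O(\hbar)$. Suppose that, for some $w\ge1$,
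$$
\star-\tau(m)=\hbar^wE+O(\hbar^{w+1}).
$$
Since $\star$ is associative, \eqref{eq:bianchi} gives $\tau(\as(m))=\hbar^w\,bE+O(\hbar^{w+1})$. Now $\as(m)$ is an oscillatory cochain, so $bE$ has order at most $w$ by Lemma \ref{lem:tau}(1). If $w=1$, the antisymmetrization of $E$ has order at most $1$ by Lemma \ref{lem:tau}(4).

Lemma \ref{lem:order} thus gives $E=bF+E'$, with $E'$ of order at most $w$. Transporting $\star$ along $\id+\hbar^wF$ changes it by $-\hbar^w\,bF+O(\hbar^{w+1})$. We also add to $m$ a cochain with expansion $\hbar^wE'+O(\hbar^{w+1})$. After these changes, $\star-\tau(m)=O(\hbar^{w+1})$.

The composite equivalences converge $\hbar$-adically as $w\to\infty$, and the limiting star product lies in $\cD(2)$ by Lemma \ref{lem:tau}(2). We may therefore assume that $\tau(m)=\star$, and hence that $\as(m)\in\cK(3)$. From now on we only change $m$ by elements of $\cK(2)$.

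\medskip\noindent\emph{Step 2: associativity modulo $\hbar$.}
The symbol of $m$ has no zeros on $M$. By Lemma \ref{lem:top}(3), we can make $m$ elliptic by adding a cochain which vanishes near $M$. Then
$$
\sigma(m\circ_1m)=r\,\sigma(m\circ_2m)
$$
for a nowhere zero function $r$ on $U_3$, and $r-1$ is flat by Lemma \ref{lem:tau}(3). By Lemma \ref{lem:top}(2), $r=e^c$ with $c\in C^3_\fl(U)$.

There are two ways of passing from the bracketing $((12)3)4$ to $1(2(34))$. By \eqref{eq:symb}, they multiply the symbol by the inverses of the two sides of
$$
r(g_1,g_2,g_3)\,r(g_1,g_2g_3,g_4)\,r(g_2,g_3,g_4)=r(g_1g_2,g_3,g_4)\,r(g_1,g_2,g_3g_4).
$$
So this identity holds, that is, $e^{\delta c}=1$. Since $\delta c$ vanishes on $M$, we get $\delta c=0$.

By Theorem \ref{thm:flat}, $c=\delta\beta$ with $\beta$ flat. The section $(e^\beta-1)\sigma(m)$ is flat, so it is the symbol of an element of $\cK(2)$, which we add to $m$. This multiplies $\sigma(m)$ by $e^\beta$, and by \eqref{eq:symb} it multiplies $r$ by $e^{-\delta\beta}$. The new $m$ is elliptic and satisfies $\as(m)\in\hbar\,\cO(3)$.

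\medskip\noindent\emph{Step 3: associativity to all orders.}
Suppose that $\as(m)=\hbar^kC$ with $k\ge1$. Then $C\in\cK(3)$, so $\sigma(C)$ is flat. By \eqref{eq:bianchi} we have $b_mC=0$, and Lemma \ref{lem:delta} gives $\delta\sigma(C)=0$. By Theorem \ref{thm:flat} and Lemma \ref{lem:tau}(3), there is a $B\in\cK(2)$ with $\delta\sigma(B)=\sigma(C)$. Then
$$
\as(m+\hbar^kB)=\hbar^k(C-b_mB)+\hbar^{2k}\as(B)\ \in\ \hbar^{k+1}\cO(3).
$$
All these corrections are defined on the same set $U_2$, and they converge $\hbar$-adically. The limit is a quantization with expansion $\star$. This proves (1).

\medskip\noindent\emph{Step 4: every equivalence $T:\tau(m)\to\tau(m')$ lies in $\cD(1)$.}
Suppose that $T-\tau(P)=\hbar^wF+O(\hbar^{w+1})$ for some $P\in\cO(1)$ and some $w\ge1$. For $w=1$ this holds with $P=\id$. Since $T$ is an equivalence,
$$
\tau\big(P\circ m-m'\circ(P,P)\big)=\hbar^w\,bF+O(\hbar^{w+1}).
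$$
Hence $bF$ has order at most $w$, and so does $F$ by Lemma \ref{lem:order}. By Lemma \ref{lem:tau}(1), we can correct $P$ so that $T-\tau(P)=O(\hbar^{w+1})$. Since $\cD(1)$ is closed, $T=\tau(P)$ for some $P$.

By Lemma \ref{lem:top}(3), we can take $P$ elliptic. Replacing $m$ by $P\cdot m$, we are reduced to the case $\tau(m)=\tau(m')$ and $T=\id$.

\medskip\noindent\emph{Step 5: if $m'-m\in\cK(2)$, then $m'=P\cdot m$ for some elliptic $P\in\id+\cK(1)$.}
As in Step 2, $\sigma(m')=e^\beta\sigma(m)$ with $\beta$ flat. Both symbols are associative, so $\delta\beta=0$. By Theorem \ref{thm:flat}, $\beta=\delta\gamma$ with $\gamma$ flat. Choose $P\in\id+\cK(1)$ with symbol $e^{-\gamma}$. Then \eqref{eq:symb} gives $\sigma(P\cdot m)=e^{\delta\gamma}\sigma(m)=\sigma(m')$.

We may thus suppose that $m'=m+\hbar^kB$, with $k\ge1$ and $B\in\cK(2)$. By \eqref{eq:bianchi} and Lemma \ref{lem:delta}, $\sigma(B)$ is a flat cocycle. So $\sigma(B)=\delta\sigma(A)$ for some $A\in\cK(1)$, and
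$$
(\id-\hbar^kA)\cdot m\equiv m+\hbar^k\,b_mA\equiv m'\pmod{\hbar^{k+1}}.
$$
The product of these operators converges to the required $P$.

\medskip\noindent\emph{Step 6: if $P\cdot m=m$ and $\tau(P)=\id$, then $P=\id$.}
We have $\sigma(P)=e^\gamma$ with $\gamma$ flat, and $P\cdot m=m$ gives $\delta\gamma=0$. Since $C^0_\fl(U)=0$, Theorem \ref{thm:flat} says that there are no nonzero flat $1$-cocycles. So $\gamma=0$. If now $P=\id+\hbar^kA$ with $k\ge1$, then $\sigma(A)$ is again a flat $1$-cocycle, and hence zero. By induction, $P=\id$.

This proves (2). The last assertion of the theorem follows from (1), (2) and \cite{Ko}.
\end{proof}

\begin{remark}
Step 1 is close in spirit to the results on natural star products in \cite{GR,Kb}. Its point is that the phase can be prescribed in advance to be that of the given groupoid. Step 2 produces an associative half-density in the sense of \cite{CL}, with prescribed Taylor series.
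\end{remark}

\section{Non-formal star products and Hochschild cohomology}\label{sec:app}

In this section we translate Theorem \ref{thm:main} into statements about products of functions and of wave packets. We then prove the Van Est theorem for oscillatory cochains.

\subsection{Products of wave packets}

For subsets $Z_1,Z_2$ of a local or global groupoid, $Z_1\cdot Z_2$ denotes the set of products of composable pairs.

\begin{corollary}\label{cor:local}
Let $M$ be any Poisson manifold, and let $\star$ be a star product on it. There are a neighborhood $W$ of the zero section of $T^*M$ and a family of bilinear maps
$$
\star_\hbar:C_c^\infty(M)\times C_c^\infty(M)\to C_c^\infty(M),\qquad 0<\hbar\le1,
$$
given by a locally finite sum of integrals \eqref{eq:local}, with the following properties.
\begin{enumerate}
\item For $f$ and $g$ independent of $\hbar$, the product $f\star_\hbar g$ has an asymptotic expansion, and this expansion is a star product equivalent to $\star$.
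\item For all wave packets $u_1,u_2,u_3$ with wave front set in $W$,
$$
\WF(u_1\star_\hbar u_2)\subset\WF(u_1)\cdot\WF(u_2),\qquad
(u_1\star_\hbar u_2)\star_\hbar u_3=u_1\star_\hbar(u_2\star_\hbar u_3)+O(\hbar^\infty).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
Take a local admissible domain and a quantization $m$ with $\tau(m)$ equivalent to $\star$. Let $\{\chi_\alpha\}$ be a partition of unity subordinate to a locally finite cover of $M$ by relatively compact charts. Let $\psi_\alpha$ be compactly supported in the same chart as $\chi_\alpha$, and equal to $1$ near $\supp\chi_\alpha$.

In that chart, take a Borel sum in $\hbar$ of the amplitude of $m$. Multiply it by $\chi_\alpha(x)$ and by a cut-off function in $p$ which has small support and equals $1$ near $p=0$. Apply the resulting operator \eqref{eq:local} to $(\psi_\alpha u_1,\psi_\alpha u_2)$, and define $u_1\star_\hbar u_2$ as the sum over $\alpha$.

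The kernel of $\star_\hbar$ has wave front set in $\Lambda_2$, and it represents $m$ on a neighborhood $U_2'$ of $M$ in $U_2$. This gives (1). By paracompactness, we can choose $W\subset U_1$ so small that every composable triple in $W$ lies in $U_3$ and has all its faces in $U_2'$. At such triples, the kernel of the associator of $\star_\hbar$ represents $\as(m)=0$. Then (2) follows from (F2).
\end{proof}

On a global domain there is no restriction on the wave front sets, and we obtain an algebra.

\begin{corollary}\label{cor:global}
Let $\G\toto M$ be a Hausdorff symplectic groupoid with $2$-connected source fibers, and let $\star$ be a star product on $M$. The space $\Gamma_c(\G,\cW)$ of wave packets on $\G$ has an associative product, given by an elliptic Fourier integral operator, such that
$$
\supp(u_1u_2)\subset\supp(u_1)\cdot\supp(u_2).
$$
The compactly supported elements of $C^\infty(M)[[\hbar]]$ form a subalgebra, on which the product is equivalent to $\star$. The operator is determined by these properties up to equivalence.
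\end{corollary}

\begin{proof}
Let $m$ be a quantization with $\tau(m)$ equivalent to $\star$. Since $B_2\G$ is closed in $\G\times\G$, the composable pairs in $\supp(u_1)\times\supp(u_2)$ form a compact set. Near this set, $m$ is a finite sum of kernels \eqref{eq:FIO}, each supported in a product of charts. We apply these to $(u_1,u_2)$ and add the results. By (F2) and the cocycle condition, the sum is independent of the choices and has the stated support. The associator of this product is the operator defined in the same way by $\as(m)=0$. Uniqueness is Theorem \ref{thm:main}(2).
\end{proof}

\begin{remark}
We do not treat global groupoids whose source fibers have nontrivial $\pi_2$. There one expects integrality conditions on $\hbar$ and on the star product, as already happens for the pair groupoid of a sphere (see \cite{KM,WX}). Corollary \ref{cor:local} is not affected by this.
\end{remark}

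\subsection{Quantization of the source and target maps}

The maps $\tar$ and $\sour$ form a dual pair of symplectic realizations of $M$. A quantization of the multiplication quantizes this pair as well.

\begin{corollary}\label{cor:dual}
Let $m$ be a quantization of an admissible domain, and let $\star=\tau(m)$. For $f\in C^\infty(M)[[\hbar]]$, the pseudodifferential operators $\mathsf L_f=m\circ_1f$ and $\mathsf R_f=m\circ_2f$ on $U_1$ satisfy
$$
\mathsf L_f\mathsf L_g=\mathsf L_{f\star g},\qquad \mathsf R_f\mathsf R_g=\mathsf R_{g\star f},\qquad [\mathsf L_f,\mathsf R_g]=0.
$$
Their symbols are $\tar^*\sigma(f)$ and $\sour^*\sigma(f)$. The operators $\mathsf R_g$ are exactly the elements of $\cO(1)$ which commute with all the $\mathsf L_f$.
\end{corollary}

\begin{proof}
The three identities are instances of $\as(m)=0$. By \eqref{eq:symb}, $\sigma(\mathsf L_f)=\varepsilon\,\tar^*\sigma(f)$, where $\varepsilon=\sigma(\mathsf L_1)$ has no zeros. From $\mathsf L_1\mathsf L_1=\mathsf L_{1\star1}$ we get $\varepsilon^2=\varepsilon$, so $\varepsilon=1$. The same argument applies to $\mathsf R_f$.

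If $P$ commutes with all the $\mathsf L_f$, then $\sigma(P)$ Poisson commutes with $\tar^*C^\infty(M)$. The corresponding Hamiltonian vector fields span the tangent spaces to the source fibers, which are connected. Hence $\sigma(P)=\sour^*g$ for some $g$, and $P=\mathsf R_g+\hbar P'$. The operator $P'$ again commutes with all the $\mathsf L_f$, and we iterate.
\end{proof}

\subsection{The Van Est theorem for oscillatory cochains}

Fix a quantization $m$ and put $\star=\tau(m)$. By Lemma \ref{lem:delta} and Corollary \ref{cor:dual}, $(\cO(\bullet),b_m)$ is a complex whose reduction modulo $\hbar$ is the differentiable cochain complex $(C^\bullet(U),\delta)$. Let $HH^\bullet(\star)$ be the cohomology of $(D^\bullet[[\hbar]],b_\star)$. It is the differential Hochschild cohomology of the star product.

\begin{theorem}\label{thm:HH}
The map
$$
\tau:H^n(\cO(\bullet),b_m)[\hbar^{-1}]\longrightarrow HH^n(\star)[\hbar^{-1}]
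$$
is an isomorphism for $n\le n_0$ and is injective for $n=n_0+1$. For a local domain, it is an isomorphism in all degrees.
\end{theorem}

\begin{proof}
The complex $\cK(\bullet)$ is $\hbar$-adically complete and has no $\hbar$-torsion. By Lemma \ref{lem:tau}(3), its reduction modulo $\hbar$ is $C^\bullet_\fl(U)$. Solving order by order with Theorem \ref{thm:flat}, we get $H^n(\cK(\bullet))=0$ for $n\le n_0+1$. Hence $H^n(\cO(\bullet))\to H^n(\cD(\bullet))$ is bijective for $n\le n_0$ and injective for $n=n_0+1$.

It remains to show that $\hbar^n$ annihilates $H^n(D^\bullet[[\hbar]]/\cD(\bullet))$. Let $c\in\hbar^nD^n[[\hbar]]$ satisfy $b_\star c\in\cD(n+1)$, and write $c=\hbar^wE+O(\hbar^{w+1})$ with $w\ge n$. By Lemma \ref{lem:tau}(1), $bE$ has order at most $w$. By Lemma \ref{lem:order}, $E=bF+E'$ with $E'$ of order at most $w$.

Subtract from $c$ the coboundary $\hbar^w\,b_\star F$ and an element of $\cD(n)$ with leading term $\hbar^wE'$. The result satisfies the same hypothesis and is $O(\hbar^{w+1})$. Iterating, and using that $\cD(n)$ is closed, we conclude that $c\in\cD(n)+b_\star D^{n-1}[[\hbar]]$.
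\end{proof}

\appendix

\section{Wave packets on a global groupoid}

Here we construct the atlas which was fixed in Section \ref{sec:osc}. The method is the gluing procedure of Karasev and Maslov \cite{KM}, carried out relative to the units.

\begin{proposition}\label{prop:atlas}
Every Hausdorff symplectic groupoid $\G\toto M$ with $2$-connected source fibers has an atlas.
\end{proposition}

\begin{proof}
\emph{The charts.} Let $\kappa$ be the identification of a neighborhood of $M$ with an open subset of $T^*M$. Let $\theta_0$ be a $1$-form on $\G$ which equals $\kappa^*(\xi\,dx)$ near $M$. The closed form $\omega-d\theta_0$ vanishes near $M$. Since $H^2(\G,M;\R)=0$, it has a primitive vanishing near $M$. Thus $\omega=d\theta$, where $\theta=\kappa^*(\xi\,dx)$ on a neighborhood $N_0$ of $M$.

Choose a locally finite good cover of $\G$ by Darboux domains $V_\alpha$, such that those whose closure meets $M$ are contained in $N_0$. On the latter, take $\kappa_\alpha=\kappa$ and $f_\alpha=0$. On the others, take any Darboux chart. A function $f_\alpha$ exists because $V_\alpha$ is contractible.

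\emph{The symbols.} On each $V_\alpha\cap V_\beta$, choose a section $t_{\alpha\beta}$ of the $\mu_8$-reduction of the symbol bundle given by (F3). When both charts are $\kappa$, take the symbol of the identity. Then
$$
t_{\alpha\beta}\,t_{\beta\gamma}=z_{\alpha\beta\gamma}\,t_{\alpha\gamma},
$$
and $z$ is a \v Cech cocycle with values in the sheaf of locally constant $\mu_8$-valued functions which equal $1$ near $M$. The second cohomology of this sheaf is $H^2(\G,M;\mu_8)$, which vanishes by Lemma \ref{lem:top}.

After a locally finite refinement, we can therefore multiply the $t_{\alpha\beta}$ by sections of this sheaf so that $z=1$. After a further shrinking of the cover, there is a single neighborhood of $M$ on which all the charts are $\kappa$ and all the $t_{\alpha\beta}$ equal $\sigma(\id)$. Lift the $t_{\alpha\beta}$ to sections $T_{\alpha\beta}$ which equal $\id$ on a smaller neighborhood $N$ of $M$.

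\emph{The higher orders.} Suppose that, for some $k\ge1$,
$$
T_{\alpha\beta}T_{\beta\gamma}=(\id+\hbar^kC_{\alpha\beta\gamma})\,T_{\alpha\gamma}.
$$
The $C_{\alpha\beta\gamma}$ are pseudodifferential operators, because the functions $f_\alpha-f_\beta$ add up. By associativity and (F3), their symbols $c_{\alpha\beta\gamma}$, seen as functions on $\G$, form an additive \v Cech cocycle. They vanish on $N$.

With a partition of unity $\{\chi_\gamma\}$, put $y_{\alpha\beta}=\sum_\gamma\chi_\gamma\,c_{\gamma\alpha\beta}$. Then $c_{\alpha\beta\gamma}=y_{\beta\gamma}-y_{\alpha\gamma}+y_{\alpha\beta}$. Choose pseudodifferential operators $Y_{\alpha\beta}$ with symbols $y_{\alpha\beta}$ which vanish on $N$, and replace $T_{\alpha\beta}$ by $(\id-\hbar^kY_{\alpha\beta})T_{\alpha\beta}$. The cocycle condition now holds modulo $\hbar^{k+1}$. Neither the cover nor $N$ has changed, so the $\hbar$-adic limit of this process is an atlas.
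\end{proof}

\begin{thebibliography}{99}

\bibitem{Ca}
Cabrera, A., Generating functions for local symplectic groupoids and non-perturbative semiclassical quantization, {\em Comm. Math. Phys.} {\bf 395} (2022), 1243--1296.

\bibitem{CD}
Cabrera, A., Drummond, T., Van Est isomorphism for homogeneous cochains, {\em Pacific J. Math.} {\bf 287} (2017), 297--336.

\bibitem{CdH}
Cabrera, A., del Hoyo, M., Geometric differentiation of simplicial manifolds, arXiv:2602.09885.

\bibitem{CL}
Cabrera, A., Ledesma, G., Associative half-densities on symplectic groupoids and quantization, preprint (2025).

\bibitem{CDF}
Cattaneo, A., Dherin, B., Felder, G., Formal symplectic groupoid, {\em Comm. Math. Phys.} {\bf 253} (2005), 645--674.

\bibitem{CDF2}
Cattaneo, A., Dherin, B., Felder, G., Formal Lagrangian operad, {\em Int. J. Math. Math. Sci.} (2010), Art.~643605.

\bibitem{CDW}
Cattaneo, A., Dherin, B., Weinstein, A., Symplectic microgeometry, IV: Quantization, {\em Pacific J. Math.} {\bf 312} (2021), 355--399.

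\bibitem{CoDW}
Coste, A., Dazord, P., Weinstein, A., Groupo\"\i des symplectiques, {\em Publ. D\'ep. Math. Univ. Lyon I} {\bf 2/A} (1987), 1--62.

\bibitem{Cr}
Crainic, M., Differentiable and algebroid cohomology, van Est isomorphisms, and characteristic classes, {\em Comment. Math. Helv.} {\bf 78} (2003), 681--721.

\bibitem{Du}
Duistermaat, J.~J., Oscillatory integrals, Lagrange immersions and unfolding of singularities, {\em Comm. Pure Appl. Math.} {\bf 27} (1974), 207--281.

\bibitem{vE}
van Est, W.~T., Group cohomology and Lie algebra cohomology in Lie groups I, II, {\em Proc. Kon. Ned. Akad.} {\bf 56} (1953), 484--504.

\bibitem{GRW}
Galatius, S., Randal-Williams, O., Homological stability for moduli spaces of high dimensional manifolds. I, {\em J. Amer. Math. Soc.} {\bf 31} (2018), 215--264.

\bibitem{GS}
Guillemin, V., Sternberg, S., {\em Semi-classical analysis}, International Press (2013).

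\bibitem{GR}
Gutt, S., Rawnsley, J., Natural star products on symplectic manifolds and quantum moment maps, {\em Lett. Math. Phys.} {\bf 66} (2003), 123--139.

\bibitem{Ha}
Hawkins, E., A groupoid approach to quantization, {\em J. Symplectic Geom.} {\bf 6} (2008), 61--125.

\bibitem{Ho}
H\"ormander, L., {\em The analysis of linear partial differential operators IV}, Springer (1985).

\bibitem{Kb}
Karabegov, A., Formal symplectic groupoid of a deformation quantization, {\em Comm. Math. Phys.} {\bf 258} (2005), 223--256.

\bibitem{Ka}
Karasev, M., Analogues of the objects of Lie group theory for nonlinear Poisson brackets, {\em Math. USSR-Izv.} {\bf 28} (1987), 497--527.

\bibitem{KM}
Karasev, M., Maslov, V., {\em Nonlinear Poisson brackets. Geometry and quantization}, Transl. Math. Monogr. {\bf 119}, Amer. Math. Soc. (1993).

\bibitem{Ko}
Kontsevich, M., Deformation quantization of Poisson manifolds, {\em Lett. Math. Phys.} {\bf 66} (2003), 157--216.

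\bibitem{LR}
Landsman, N.~P., Ramazan, B., Quantization of Poisson algebras associated to Lie algebroids, {\em Contemp. Math.} {\bf 282} (2001), 159--192.

\bibitem{LBM}
Li-Bland, D., Meinrenken, E., On the van Est homomorphism for Lie groupoids, {\em Enseign. Math.} {\bf 61} (2015), 93--137.

\bibitem{Ri}
Rieffel, M., Lie group convolution algebras as deformation quantizations of linear Poisson structures, {\em Amer. J. Math.} {\bf 112} (1990), 657--685.

\bibitem{We}
Weinstein, A., Noncommutative geometry and geometric quantization, in {\em Symplectic geometry and mathematical physics}, Progr. Math. {\bf 99}, Birkh\"auser (1991), 446--461.

\bibitem{WX}
Weinstein, A., Xu, P., Extensions of symplectic groupoids and quantization, {\em J. Reine Angew. Math.} {\bf 417} (1991), 159--189.

\bibitem{Za}
Zakrzewski, S., Quantum and classical pseudogroups I, II, {\em Comm. Math. Phys.} {\bf 134} (1990), 347--395.

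\bibitem{Zw}
Zworski, M., {\em Semiclassical analysis}, Grad. Stud. Math. {\bf 138}, Amer. Math. Soc. (2012).

\end{thebibliography}
\end{document}
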